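\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\oS}{\overline\Sigma}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\LD}{\operatorname{LD}}

\begin{document}
\title[Logarithmic singularities of projections]{Logarithmic singularities of projections and spectral invariants of CR, contact and filtered manifolds}
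\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any closed filtered manifold the logarithmic singularity of a projection in the Heisenberg calculus integrates to zero. This is the hypoelliptic version of Wodzicki's vanishing theorem. It implies that the eta function of every selfadjoint Rockland differential operator is regular at the origin, and that all the residue invariants of projections introduced by Ponge in CR and contact geometry are zero. We then turn to the Rumin complex. We show that the contact invariant $\kappa(0)$ of Rumin--Seshadri vanishes in every dimension, and so does its analogue for $(2,3,5)$ distributions. We also prove a relative Cheeger--M\"uller theorem for the analytic torsion of filtered manifolds. All these results come from a semiclassical deformation of the Heisenberg calculus along which the principal symbols become commutative.
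\end{abstract}

\maketitle

\section*{Introduction}

The coefficient of the logarithm in the singularity of a kernel is a basic source of invariants in the program of Fefferman \cite{Fe}. Ponge \cite{Po3} showed that for CR invariant operators in the Heisenberg calculus this coefficient is a local CR invariant. Its integral is the noncommutative residue \cite{Po1}. It is natural to ask which global invariants are obtained in this way.

The main candidates are the residues of projections, because they do not change under deformations. The first example was Hirachi's invariant \cite{Hi}, the integral of the logarithmic singularity of the Szeg\H o kernel. Boutet de Monvel \cite{BdM} proved that it is zero. In response to a question of Fefferman, Ponge \cite{Po2} constructed many further invariants from the projections attached to the Kohn--Rossi and Rumin complexes, and left open whether any of them is nonzero. Another candidate is the constant term $\kappa(0)$ in the weighted heat trace of the Rumin complex. Rumin and Seshadri \cite{RS} showed that it is a contact invariant and that it vanishes in dimension three, and they left open the higher dimensional case. Haller \cite{Ha1} extended their construction to other filtered manifolds, notably to $(2,3,5)$ distributions.

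The question about projections also matters for spectral theory. The residue at the origin of the eta function of a selfadjoint operator is the noncommutative residue of a spectral projection, up to a constant factor. For elliptic operators it is zero by theorems of Atiyah--Patodi--Singer \cite{APS}, Gilkey \cite{Gi} and Wodzicki \cite{Wo}, and this is why the eta invariant exists. These theorems are global, since the logarithmic singularity need not vanish pointwise. For hypoelliptic operators regularity has been established for particular operators of the Rumin complex (see \cite{BHR, AQ, Ha3}). To our knowledge no general result was available.

In this paper we settle these questions on arbitrary closed filtered manifolds. We make no assumption on the osculating groups, which may have any step and may vary from point to point. In particular, CR manifolds of any codimension and with any Levi form are allowed.

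The main result (Theorem~\ref{main}) says that every projection of order zero in the Heisenberg calculus has vanishing residue. Hence the eta invariant exists for every selfadjoint Rockland differential operator (Theorem~\ref{eta}), and the invariants of \cite{Po2} are all zero (Corollary~\ref{CR}). We further show that $\kappa(0)$ and its generalization vanish on all odd-dimensional manifolds (Theorem~\ref{kappa}). Finally, we prove that the quotient of the analytic torsions of the Rumin complex twisted by two acyclic unitary flat bundles of the same rank is the quotient of their Reidemeister torsions (Theorem~\ref{CM}). For contact manifolds this last result is due to Albin--Quan \cite{AQ}, and Haller \cite{Ha2} computed the torsion of $(2,3,5)$ nilmanifolds. We do not determine whether the torsions themselves, rather than their quotients, always agree.

The difficulty is that principal symbols in the Heisenberg calculus do not commute, and their product is not local in the cotangent variables. The residue of a projection is therefore not given by a differential expression in its principal symbol. We get around this in three steps.

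In the first step we rescale the covariable \emph{isotropically} by a parameter $s$. For each $s>0$ this gives back the same algebra of operators and the same residue. On the other hand, the brackets of the osculating Lie algebras get multiplied by $s$, and as $s\to0$ the product of symbols has an expansion in bidifferential operators. In the second step we show that the residue of a projection in the resulting formal algebra is zero, by observing that its density is a null Lagrangian. In the third step we turn formal projections into actual ones, and we show that these generate the $K$-theory of the Heisenberg symbols. For the Rumin complex the same deformation restores the parity argument of odd-dimensional Riemannian geometry, and it allows a direct comparison with the Hodge Laplacian.

Several ingredients are borrowed. Scaling the brackets to zero is a standard device in hypoelliptic index theory (see \cite{Ni, Mo, Ew}); here we apply it to complete symbols. The calculus is constructed by the method of van Erp--Yuncken \cite{EY2}. The formula for formal projections is that of Fedosov \cite{Fed}, and Section~\ref{formal} can be seen as a weak form of his algebraic index theorem. Section~\ref{det} follows the usual algebra of regularized determinants and of Whitehead torsion.

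In Section~\ref{calculus}, we recall the facts about the Heisenberg calculus that we need.

In Section~\ref{semi}, we construct the semiclassical deformation.

In Section~\ref{formal}, we prove the vanishing of the residues of formal projections.

In Section~\ref{proj}, we prove the main result and apply it to eta functions and to CR geometry.

In Section~\ref{det}, we study two determinants on the Heisenberg calculus and their semiclassical limits.

In Section~\ref{rumin}, we use them to prove the results on the Rumin complex.

\section{The Heisenberg Calculus and Logarithmic Singularities}\label{calculus}

Throughout the paper $M^n$ is a closed \emph{filtered manifold}. This means that we are given subbundles $0=H^0\subset H^1\subset\dots\subset H^r=TM$ such that $[H^i,H^j]\subset H^{i+j}$. The bracket makes $\fg_x=\bigoplus H^j_x/H^{j-1}_x$ a graded nilpotent Lie algebra. The \emph{osculating group} $G_x$ is $\fg_x$ with the Baker--Campbell--Hausdorff product.

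We fix a splitting $TM=V_1\oplus\dots\oplus V_r$ with $H^j=V_1\oplus\dots\oplus V_j$, which identifies $\fg_x$ with $T_xM$. We also fix a Riemannian metric for which the splitting is orthogonal, and a metric connection $\nabla$ which preserves it. Let $\exp$ be the exponential map of $\nabla$. The dilation $\delta_t$ acts by $t^j$ on $V_j$ and on $V_j^*$. We let $Z$ be its generator on $T^*M$, and we set $Q=\sum j\operatorname{rk}V_j$.

For $m\in\R$ let $S^m$ be the Fr\'echet space of symbols $a\sim\sum_{j\geq0}a_{m-j}$ on $T^*M$, where $a_{m-j}(x,\delta_t\xi)=t^{m-j}a_{m-j}(x,\xi)$. We write $a(x,\xi)=\int e^{iv\cdot\xi}k_a(x,dv)$. The distribution $k_a(x,\cdot)$ on $T_xM$ is smooth and rapidly decreasing away from the origin. Let $\chi(v)$ be a cutoff function with small support which is equal to $1$ near $v=0$, and set
\begin{equation}
\Op(a)u(x)=\int k_a(x,dv)\,\chi(v)\,u(\exp_xv).
\end{equation}
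For operators between Hermitian vector bundles we insert the parallel transport of a unitary connection. The Heisenberg calculus consists of the Fr\'echet spaces $\Psi^m=\Op(S^m)+\Psi^{-\infty}$, where $\Psi^{-\infty}$ denotes the smoothing operators (see \cite{EY2, DH1, CY1}). When $H^1=TM$ this is the classical calculus. When $H^1$ is a hyperplane bundle and $r=2$ it is the calculus of Beals--Greiner \cite{BG} used in \cite{Po3}.

Let $P=\Op(a)$ have integer order. Its Schwartz kernel has a logarithmic singularity $-c_P(x)\log\|\exp_x^{-1}y\|$, where $\|\cdot\|$ is a homogeneous norm. The \emph{noncommutative residue} of $P$ is
\begin{equation}
\Res P=\int_M\tr c_P(x)=\res(a),\qquad \res(a):=(2\pi)^{-n}\int_{S^*M}\tr a_{-Q}\ \iota_Z(dx\,d\xi).
\end{equation}

Principal symbols are multiplied by convolving their kernels on the groups $G_x$. Let $\Sigma$ be the algebra of scalar principal symbols of order zero. Its elements act boundedly on the spaces $L^2(G_x)$. We let $\oS$ be its completion for the supremum of these operator norms. We call $P\in\Psi^m$ a \emph{Rockland operator} when it has a two-sided parametrix in $\Psi^{-m}$. Equivalently, $P$ and $P^*$ satisfy the Rockland condition \cite{DH1}.

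\begin{proposition}[\cite{EY2, DH1, DH2, Ew, CY2, Ha1}]\label{facts}
1) The calculus is closed under products and adjoints, and $\Psi^0$ acts boundedly on $L^2$. The residue is a trace on operators of integer order, and $\Res P^*=\overline{\Res P}$.\smallskip

2) An element of $M_N(\Sigma)$ which is invertible in $M_N(\oS)$ is invertible in $M_N(\Sigma)$. An operator with invertible principal symbol is a Rockland operator.\smallskip

3) Let $A\geq0$ be a Rockland differential operator of order $m>0$. Its powers $A^{-z}$, taken to be zero on $\ker A$, form a holomorphic family of order $-mz$ in the calculus, with locally determined symbols. If $P$ has integer order, then $\Tr PA^{-z}$ is meromorphic, and at $z=0$ it has at most a simple pole, with residue $m^{-1}\Res P$. If $P$ is differential, then $\Tr Pe^{-tA}$ has an asymptotic expansion in powers of $t^{1/m}$ with local coefficients, smoothly in auxiliary parameters.
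\end{proposition}

For scalar operators set $\cA=\Psi^0/\Psi^{-Q-1}$. The residue is a continuous trace on $\cA$.

\begin{lemma}\label{frechet}
The matrix algebras over $\Psi^0$ and $\cA$ are Fr\'echet algebras in which the invertible elements form an open set and inversion is continuous. The principal symbol induces an isomorphism $K_0(\cA)\simeq K_0(\oS)$.
\end{lemma}

\begin{proof}
The product is continuous by the closed graph and Banach--Steinhaus theorems. An element of $\Psi^0$ close to $1$ has a parametrix by Proposition~\ref{facts} and is invertible on $L^2$, so its inverse lies in $\Psi^0$. Thus the invertible elements form an open set, in $\Psi^0$ and in its quotient $\cA$. In a Fr\'echet algebra this implies the continuity of inversion. Finally, $\cA\to\Sigma$ is onto with nilpotent kernel, and $\Sigma$ is a dense Fr\'echet subalgebra of $\oS$ which is closed under holomorphic functional calculus. Hence both maps induce isomorphisms on $K_0$.
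\end{proof}

In particular, the residue defines a homomorphism $\Res:K_0(\oS)\to\C$. Our first aim is to show that it is zero.

\section{Semiclassical Families}\label{semi}

For $0<s\leq1$ we set $\Op_s(a)=\Op(a(x,s\xi))$, that is,
\begin{equation}
\Op_s(a)u(x)=\int k_a(x,dv)\,\chi(sv)\,u(\exp_xsv).
\end{equation}
Here $s\xi$ is the ordinary scalar multiple. It commutes with the dilations, so $\Op_s(a)$ lies in $\Psi^m$ when $a\in S^m$. Each of its seminorms is bounded by a power of $s^{-1}$ times a seminorm of $a$. Since $a_{-Q}\,\iota_Z(dx\,d\xi)$ is a closed form, we have
\begin{equation}\label{res-s}
\Res\Op_s(a)=s^{-n}\res(a).
\end{equation}

For $0\leq s\leq1$ let $G_{x,s}$ be the group obtained from $G_x$ by multiplying the Lie bracket by $s$. It is abelian for $s=0$. For $s>0$ the map $v\mapsto sv$ is an isomorphism from $G_{x,s}$ onto $G_x$.

\begin{proposition}\label{product}
Let $a\in C^\infty([0,1],S^m)$ and $b\in C^\infty([0,1],S^{m'})$.\smallskip

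1) There are $a\#b\in C^\infty([0,1],S^{m+m'})$ and $a^\dagger\in C^\infty([0,1],S^m)$ such that
\[
\Op_s(a)\Op_s(b)=\Op_s(a\#b),\qquad \Op_s(a)^*=\Op_s(a^\dagger),
\]
up to errors which are $O(s^\infty)$ in $\Psi^{-\infty}$. These symbols do not change when the bundles are twisted by a unitary flat bundle. The principal part of $a\#b$ is given by convolution on $G_{x,s}$.\smallskip

2) The Taylor series of $a\#b$ at $s=0$ is obtained from those of $a$ and $b$ by an associative product $a\star b=\sum s^jC_j(a,b)$ with $C_0(a,b)=ab$. In local frames each entry of $C_j(a,b)$ is a finite sum of terms
\begin{equation}\label{Cj}
c(x)\,\xi^\gamma\,\partial_\xi^\alpha a'\ \partial_\xi^\beta\partial_x^\nu b',\qquad |\alpha|+|\beta|=|\gamma|+j,
\end{equation}
where $a'$ and $b'$ are entries of $a$ and $b$. Likewise, the Taylor series of $a^\dagger$ is obtained from that of $a^*$ by operators $s^jc(x)\xi^\gamma\partial_\xi^\alpha\partial_x^\nu$ with $|\alpha|=|\gamma|+j$, and it starts with $a^*$.
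\end{proposition}

\begin{proof}
For small $v,w\in T_xM$ define $\mu(x,v,w)\in T_xM$ by $\exp_x\mu=\exp_yw$, where $y=\exp_xv$ and $w$ is carried to $T_yM$ by parallel transport. The map $\delta_t^{-1}\mu(x,\delta_tv,\delta_tw)$ extends smoothly to $t=0$, where it is the product of $G_x$. This is the smoothness of the product of the tangent groupoid, read in exponential coordinates \cite{EY1}. As this map vanishes at $v=w=0$, the map
\[
\mu_{s,t}(x,v,w)=s^{-1}\delta_t^{-1}\mu(x,s\delta_tv,s\delta_tw)
\]
is smooth in all its variables, up to $s=0$ and $t=0$. Moreover $\mu_{0,t}=v+w$, and $\mu_{s,0}$ is the product of $G_{x,s}$.

We have $\Op_s(a)\Op_s(b)u(x)=\int k(x,dv)u(\exp_xsv)$, where $k$ is the push-forward under $\mu_{s,1}$ of
\begin{equation}\label{push}
\chi(sv)\chi(sw)\,k_a(x,dv)\,k_b(\exp_xsv,dw).
\end{equation}
For bundles there is a further factor, the holonomy around a geodesic triangle. It is a smooth function of $(x,sv,sw)$, and a flat bundle does not contribute to it. We define $a\#b$ as the Fourier transform of $k$.

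Split each of $k_a$ and $k_b$ into a distribution with small support and a Schwartz function. On the support of (\ref{push}) we have $|\mu_{s,1}|\leq C(|v|+|w|)$, and $\mu_{s,1}$ is a diffeomorphism in each of $v$ and $w$. The derivatives of these diffeomorphisms and of their inverses, in all variables including $s$, grow at most polynomially. Therefore the terms with a Schwartz factor contribute to $k$ a Schwartz function which depends smoothly on $s\in[0,1]$.

For the remaining term we use the following criterion \cite{EY2, CY1}, which allows arbitrary smooth parameters. A compactly supported distribution $k$ has its Fourier transform in $S^m$ if and only if $k=k_1$ for a smooth family $(k_t)_{t\in\R}$ of compactly supported distributions such that
\begin{equation}\label{zoom}
(\delta_\lambda)_*k_{\lambda t}-\lambda^mk_t\quad\text{is smooth in all variables for each }\lambda>0.
\end{equation}
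Such a family is singular only at $v=0$, so we may multiply it by $\chi(\delta_tv)$. Choose such families for $k_a$ and $k_b$, with $x$ and $s$ as parameters. Let $k_t$ be the push-forward of $k_{a,t}(x,dv)\,k_{b,t}(\exp_xs\delta_tv,dw)$ under $\mu_{s,t}$, with the holonomy evaluated at $(s\delta_tv,s\delta_tw)$. This operation gives a smooth result whenever one factor is smooth. In addition, $\delta_\lambda\mu_{s,\lambda t}(x,v,w)=\mu_{s,t}(x,\delta_\lambda v,\delta_\lambda w)$. Hence $k_t$ satisfies (\ref{zoom}) with exponent $m+m'$, smoothly in $s\in[0,1]$. This shows that $a\#b\in C^\infty([0,1],S^{m+m'})$. Its principal part is read off at $t=0$.

The error term comes from $(1-\chi(sv))k$, which is smooth and $O(s^\infty)$. The adjoint is treated in the same way, since its kernel is $k_a(\exp_xsv,-dv)^*$ times a smooth function of $(x,sv)$.

Finally, $\mu_{s,1}\sim v+w+\sum_{j\geq1}s^j\mu_j$, where $\mu_j$ is a polynomial in $(v,w)$ which is homogeneous of degree $j+1$ in the ordinary sense. Apart from the dependence of $a$ and $b$ on $s$, all other occurrences of $s$ are through $sv$ and $sw$. Taylor's formula and the Fourier transform then give (\ref{Cj}), and similarly for the adjoint.
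\end{proof}

Notice that the operators $C_j$ do not raise the order of symbols. Unlike in the classical calculus, they need not lower it.

\begin{definition}
A family $P_s\in\Psi^m$, defined for small $s>0$, is \emph{semiclassical} if $P_s=\Op_s(a)+O(s^\infty)$ in $\Psi^m$ for some $a\in C^\infty([0,1],S^m)$. Let $\sum s^ja^{(j)}$ be the Taylor series of $a$. The family is \emph{elliptic} if $a^{(0)}$ has a pointwise inverse in $S^{-m}$. It is \emph{even} if $a^{(j)}(x,-\xi)=(-1)^ja^{(j)}(x,\xi)$ for all $j$, and \emph{odd} if this holds with the opposite sign.
\end{definition}

For instance, if $X$ is a section of $V_j$, then $s\nabla_X$ is an odd semiclassical family of order $j$. A bundle map multiplied by $s$ is odd of order zero.

\begin{lemma}\label{closed}
1) Semiclassical families are closed under products and adjoints. An elliptic family is invertible for small $s$, and its inverse is semiclassical. Parity is multiplicative, and is preserved by adjoints and inverses.\smallskip

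2) For a family of integer order we have $\Res P_s\sim\sum s^{j-n}\res(a^{(j)})$. If $P_s$ is even, only even values of $j$ contribute.
\end{lemma}

\begin{proof}
Products and adjoints are handled by Proposition~\ref{product} and the polynomial bounds on $\Op_s$. If $P_s$ is elliptic, its Taylor series has a $\star$-inverse in $S^{-m}[[s]]$. Borel's lemma gives a semiclassical family $P_s'$ such that $P_s'P_s=1+R_s$, with $R_s=O(s^\infty)$ in $\Psi^0$, and likewise for $P_sP_s'$. By Lemma~\ref{frechet} the inverse of $1+R_s$ exists and is bounded in $\Psi^0$, so it is $1+O(s^\infty)$. The statement on parity follows from (\ref{Cj}). Part 2) follows from (\ref{res-s}), since $\res$ is invariant under $\xi\mapsto-\xi$.
\end{proof}

All these estimates are uniform with respect to additional parameters ranging over a compact interval.

\section{Residues of Formal Projections}\label{formal}

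Let $Y$ be the manifold of orthogonal projections in $M_N(\C)$, and let $e$ be a smooth map from an open subset of $T^*M$ to $Y$. The series $e\star e-e$ has no constant term. Set $f(r)=\frac12((1+4r)^{-1/2}-1)$ and
\begin{equation}\label{fedosov}
\hat e=e+(2e-1)\star f(e\star e-e)=\sum_{j\geq0}s^j\hat e_j,
\end{equation}
where the power series $f$ is evaluated with the product $\star$. As $(2e-1)^{\star2}=1+4(e\star e-e)$, we have $(2\hat e-1)^{\star2}=1$. Thus $\hat e\star\hat e=\hat e$. Each $\hat e_j$ is a polynomial in $\xi$ and in the derivatives of $e$, with coefficients that are smooth in $x$.

Let $\Omega$ be the algebra of those differential forms on the space of jets of maps $T^*M\to Y$ which are polynomial in $\xi$ and in the derivatives of positive order, with coefficients that are smooth on $M\times Y$. This condition does not depend on local coordinates. For $\omega\in\Omega$ we denote by $\omega(e)$ its pull-back by the jet of $e$. A \emph{Lagrangian} is an element of $\Omega$ of the form $L\,dx\,d\xi$. It is \emph{null} if the first variation of its integral vanishes for all compactly supported variations of all local maps $e$.

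The next lemma is the polynomial version of a standard result on the variational bicomplex (cf.~\cite{Ta, An}). We give the proof because we need the polynomial dependence.

\begin{lemma}\label{null}
If $\lambda$ is a null Lagrangian, then there are a $2n$-form $\beta$ on $M\times Y$ and a form $\eta\in\Omega$ such that, for all $e$,
\[
\lambda(e)=(\pi,e)^*\beta+d\eta(e),
\]
where $\pi:T^*M\to M$ is the projection.
\end{lemma}

\begin{proof}
Let $y=(x,\xi)$ and $u$ be local coordinates on $T^*M$ and $Y$. Let $\theta_I=du_I-\sum u_{Ii}dy^i$ be the contact forms. Write $\Omega=\bigoplus\Omega^{p,q}$, where $p$ is the degree in the $\theta_I$ and $q$ is the degree in the $dy^i$. Accordingly $d=d_H+d_V$, where $d_H$ raises $q$ and $d_V$ raises $p$.

Let $p\geq1$, and filter $\Omega^{p,q}$ by the sum of the orders $|I|$ of the contact factors. Represent the multi-index of the $l$-th factor by a monomial in variables $\zeta^{(l)}$. On the associated graded complex, $d_H$ is multiplication by $\sum_i(\zeta_i^{(1)}+\dots+\zeta_i^{(p)})dy^i$. This is the alternating part of the Koszul complex of a regular sequence, so it is exact for $q<2n$. For $p=1$ and $q=2n$ its cokernel consists of the terms with $I=\emptyset$. The graded differential is linear over functions, so a partition of unity on $M\times Y$ gives the same statements globally. By induction on the filtration, $(\Omega^{p,\bullet},d_H)$ is exact in degrees $q<2n$. In the same way, every element of $\Omega^{1,2n}$ is $d_H$-exact modulo terms with $I=\emptyset$.

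For $d_V\lambda$ these last terms form the Euler--Lagrange expression of $\lambda$, which is zero. Hence $d_V\lambda=-d_H\lambda_1$ with $\lambda_1\in\Omega^{1,2n-1}$. Then $d_V\lambda_1$ is $d_H$-closed, so it is equal to $-d_H\lambda_2$ with $\lambda_2\in\Omega^{2,2n-2}$, and so on. As $d_H$ is injective on $\Omega^{2n+1,0}$, the form $\Lambda=\lambda+\lambda_1+\dots+\lambda_{2n}$ is closed. Moreover $\Lambda(e)=\lambda(e)$.

Now $\Omega$ is the complex of global sections of a complex of fine sheaves on the compact manifold $M\times Y$. The homotopy formula of the Poincar\'e lemma preserves polynomial dependence, so this complex is a resolution of the constant sheaf. It therefore has the same cohomology as the de Rham complex of $M\times Y$. Thus $\Lambda=\beta+d\eta$, with $\beta$ and $\eta$ as required.
\end{proof}

\begin{proposition}\label{formalzero}
Let $e:T^*M\setminus0\to Y$ be invariant under the dilations. Then each $\hat e_j$ is a finite sum of homogeneous functions of degree at most zero, and $\res(\hat e_j)=0$.
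\end{proposition}

\begin{proof}
The first assertion holds because the operators $C_j$ are polynomial in $\xi$ and do not raise the order.

For $a\in S^{-\infty}$ we have $\Tr\Op_s(a)=(2\pi s)^{-n}\int\tr a\,dx\,d\xi$. By Proposition~\ref{product} it follows that $\int\tr(a\star b-b\star a)\,dx\,d\xi=0$ when $a$ and $b$ have compact support. Since $\star$ is local, it is enough that one of them has compact support. Consider a compactly supported variation of any local map to $Y$, and let $p'$ be the corresponding variation of the formal projection $p$ given by (\ref{fedosov}). Differentiating $p\star p=p$ gives $p'=[[p',p],p]$, with $\star$-commutators. Hence $\int\tr p'\,dx\,d\xi=0$. This shows that each $\tr\hat e_j\,dx\,d\xi$ is a null Lagrangian.

We apply Lemma~\ref{null} to it. Since $e$ is invariant under the dilations, the map $(\pi,e)$ factors through $S^*M$, which has dimension $2n-1$. Thus $(\pi,e)^*\beta=0$, and
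\[
\tr\hat e_j\,dx\,d\xi=d\eta(e).
\]
As $\eta$ is polynomial, $\eta(e)$ is a finite sum of forms which are homogeneous under the dilations. Let $\eta_0$ be its invariant component. Then $\tr(\hat e_j)_{-Q}\,dx\,d\xi=d\eta_0$, and Cartan's formula gives $\iota_Zd\eta_0=-d\iota_Z\eta_0$. The integral of this form over $S^*M$ is zero.
\end{proof}

\section{Logarithmic Singularities of Projections}\label{proj}

\subsection{$K$-theory of the principal symbols}
Let $\bG$ be the bundle of groups $G_{x,s}$ over $M\times[0,1]$. Let $\Sigma(\bG)$ be the algebra of principal symbols of order zero which depend smoothly on $s$, with the product of Proposition~\ref{product}. Its involution is pointwise conjugation. We denote by $\|a\|_s$ the supremum over $x$ of the norms of $a$ on $L^2(G_{x,s})$. The Cotlar--Stein proof of $L^2$-boundedness is uniform over a compact family of group laws, so $\|a\|_s$ is bounded by a fixed seminorm of $a(s)$. Let $\oS(\bG)$ be the completion for the norm $\sup_s\|a\|_s$.

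Evaluation at $s=0$ maps $\oS(\bG)$ to $C(S^*M)$. For $s>0$ the substitution $\xi\mapsto s\xi$ gives a homomorphism $\epsilon_s:\oS(\bG)\to\oS$ with $\|\epsilon_sa\|=\|a\|_s$. For each $a$ the path $s\mapsto\epsilon_sa$ is continuous on $(0,1]$. Hence all the $\epsilon_s$ induce the same map in $K$-theory.

\begin{proposition}\label{onto}
The map $K_0(\oS(\bG))\to K_0(\oS)$ induced by $\epsilon_1$ is onto.
\end{proposition}

\begin{proof}
We follow Ewert's computation of $K_*(\oS)$ in \cite{Ew}, keeping track of the parameter $s$. Let $G$ be the bundle of the groups $G_x$, that is, the restriction of $\bG$ to $s=1$.

Let $U\subset M$ be a closed set over which the bundles $V_j$ are trivial. A frame ordered by decreasing degree spans a flag of ideals in the Lie algebra of each $G_{x,s}$. Thus $C^*(\bG|_U)$ and $C^*(G|_U)$ are obtained from $C(U\times[0,1])$ and $C(U)$ by $n$ successive crossed products by $\R$, compatibly with restriction. By the naturality of Connes' Thom isomorphism \cite{Co}, restriction is an isomorphism in $K$-theory over $U$. By Mayer--Vietoris the same holds for $C^*(\bG)\to C^*(G)$.

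Let $J(\bG)$ and $J(G)$ be the kernels of the maps onto $C(M\times[0,1])$ and $C(M)$ given by the trivial representations. The dilations act on these ideals by automorphisms, which we still denote by $\delta_\lambda$. The five lemma and one more Thom isomorphism show that restriction induces an isomorphism
\begin{equation}\label{Kiso}
K_0(J(\bG)\rtimes\R_+)\simeq K_0(J(G)\rtimes\R_+).
\end{equation}

We now use the generalized fixed point construction of \cite{Ew}. Smooth families of Schwartz functions with integral zero on the fibers carry the two inner products
\[
{}_\bullet\langle f,g\rangle=\int_0^\infty\delta_\lambda(f*g^*)\,\frac{d\lambda}\lambda,\qquad \langle f,g\rangle_\bullet(\lambda)=f^**\delta_\lambda g.
\]
It is proved in \cite{Ew} that for $G$ they complete to an imprimitivity bimodule between $\oS$ and $J(G)\rtimes\R_+$.

The same formulas make sense on $\bG$. The first inner product lies in $\Sigma(\bG)$, because the Fourier transform of $f*g^*$ is a Schwartz function which vanishes at $\xi=0$. The second lies in $L^1(\R_+,J(\bG))$, because the vanishing of the integrals bounds its $L^1$-norm by $C\min(\lambda,\lambda^{-1})$. Positivity and the algebraic identities are checked on each fiber. We thus obtain an imprimitivity bimodule between a $C^*$-subalgebra $B\subset\oS(\bG)$ and an ideal of $J(\bG)\rtimes\R_+$. This ideal maps onto the fiber of $J(\bG)\rtimes\R_+$ at every $s\in[0,1]$. For $s>0$ this is the result just quoted. For $s=0$ it holds because $\R_+$ acts freely and properly on $T^*M\setminus0$. Hence the ideal is the whole algebra.

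The bimodule is compatible with restriction to $s=1$. By (\ref{Kiso}) the map $K_0(B)\to K_0(\oS)$ is therefore an isomorphism. It factors through $K_0(\oS(\bG))$.
\end{proof}

\subsection{The vanishing theorem}
We can now prove the main result.

\begin{theorem}\label{main}
Let $M$ be a closed filtered manifold and let $E$ be a vector bundle over $M$. If $\Pi\in\Psi^0(M,E)$ and $\Pi^2-\Pi$ is smoothing, then
\[
\Res\Pi=\int_M\tr c_\Pi(x)=0.
\]
\end{theorem}

\begin{proof}
After adding a complement to $E$ we may regard $\Pi$ as an idempotent matrix over $\cA$. By Lemma~\ref{frechet} and Proposition~\ref{onto} it is enough to show that $\Res[\epsilon_1p]=0$ for every orthogonal projection $p\in M_N(\oS(\bG))$.

Let $\varepsilon=\frac1{10}$. Choose $b\in M_N(\Sigma(\bG))$ with $\|b-p\|<\varepsilon$. Choose also a smooth map $e:S^*M\to Y$ whose uniform distance to the value of $p$ at $s=0$ is less than $\varepsilon$. We extend $e$ to a dilation invariant map on $T^*M\setminus0$, and regard it as an element of $M_N(\Sigma(\bG))$ independent of $s$.

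Set $c=b-e$. Then $\sup|c(0)|<2\varepsilon$, so $g=(4\varepsilon^2-c(0)^*c(0))^{1/2}$ is a smooth symbol. In $M_N(\Sigma(\bG))$ we have $4\varepsilon^2-c^*c=g^*g+O(s)$. Hence $\|c\|_s^2\leq4\varepsilon^2+O(s)$, and so
\begin{equation}\label{close}
\limsup_{s\to0}\|p-e\|_s\leq3\varepsilon.
\end{equation}

By Borel's lemma there is $a\in C^\infty([0,1],S^0)$ whose Taylor coefficients agree with the $\hat e_j$ for $|\xi|\geq1$. Let $P_s$ be the class of $\Op_s(a)$ in $M_N(\cA)$. As $\hat e\star\hat e=\hat e$, Proposition~\ref{product} shows that $R_s=P_s^2-P_s$ is $O(s^\infty)$ in $M_N(\cA)$. By Lemma~\ref{frechet} the element $f(R_s)$ is defined by holomorphic functional calculus for small $s$. It is the product of $R_s$ and a bounded family, so it is $O(s^\infty)$. As in (\ref{fedosov}),
\[
\Pi_s=P_s+(2P_s-1)f(R_s)
\]
is an exact idempotent in $M_N(\cA)$. Since each seminorm of $P_s$ grows at most like a power of $s^{-1}$, we have $\Pi_s-P_s=O(s^\infty)$. Lemma~\ref{closed} and Proposition~\ref{formalzero} then give
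\begin{equation}\label{small}
\Res\Pi_s=O(s^\infty).
\end{equation}

On the other hand, the principal symbol of $\Pi_s$ is $\epsilon_se+O(s)$ in the norm of $M_N(\oS)$. By (\ref{close}) its distance to the orthogonal projection $\epsilon_sp$ is less than $1$ for small $s$, so the two are similar. Thus $\Res\Pi_s=\Res[\epsilon_sp]=\Res[\epsilon_1p]$. This number does not depend on $s$, so it is zero by (\ref{small}).
\end{proof}

\subsection{Eta functions and CR invariants}
A selfadjoint Rockland differential operator of positive order has discrete spectrum. Its eta function is the meromorphic continuation of $\eta_D(z)=\sum_{\lambda\neq0}\operatorname{sign}(\lambda)|\lambda|^{-z}$, where $\lambda$ runs over the eigenvalues.

\begin{theorem}\label{eta}
Let $D$ be a selfadjoint Rockland differential operator of order $m>0$ on a closed filtered manifold. Then $\eta_D(z)$ is holomorphic at $z=0$.
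\end{theorem}

\begin{proof}
We apply Proposition~\ref{facts} to $D^2$. The operator $S=D(D^2)^{-1/2}$ lies in $\Psi^0$, and $\eta_D(z)=\Tr S(D^2)^{-z/2}$ has at most a simple pole at $z=0$, with residue $m^{-1}\Res S$. The operator $\frac12(1+S)$ is idempotent modulo the smoothing projection onto $\ker D$. As $\Res1=0$, Theorem~\ref{main} gives $\Res S=0$.
\end{proof}

The invariants of \cite{Po2} are by definition the residues of certain projections of order zero in the Heisenberg calculus. Therefore we obtain:

\begin{corollary}\label{CR}
On a closed CR manifold the Szeg\H o projections on forms and the projections onto the kernels of $\overline\partial_b$ and $\overline\partial_b^*$ have vanishing residue whenever they lie in $\Psi^0$. The same holds on a closed contact manifold for the generalized Szeg\H o projections and for the projections attached to the Rumin complex. In particular, all the invariants of \cite{Po2} are zero.
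\end{corollary}

\section{Determinants and Their Semiclassical Limits}\label{det}

\subsection{Two traces}
We treat two settings at the same time. In each of them we have a trace $\tau$ on operators of integer order between Hermitian bundles, with $\tau(P^*)=\overline{\tau(P)}$. We also have a number $L(A)$ attached to each nonnegative Rockland differential operator $A$ of order $m>0$ which is invertible in that setting.

\smallskip
(R) Operators are taken modulo smoothing operators and $\tau=\Res$. We set $L(A)=-m\,z(A)$, where $z(A)$ is the constant term in the expansion of $\Tr e^{-tA}$.

\smallskip
(F) We fix two unitary flat bundles $F$ and $F'$ of the same rank. An operator $P_0$ supported near the diagonal can be twisted by $F$ and $F'$ by parallel transport. An operator in this setting is a pair $P=(P_0^F+R,P_0^{F'}+R')$, where $R$ and $R'$ are smoothing, and we set
\[
\tau(P)=\Tr R-\Tr R'.
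\]
This does not depend on the choice of $P_0$, because the ranks are equal. It is a trace, because twisting is multiplicative on operators with small enough support. We set $L(A)=\log\det A^F-\log\det A^{F'}$, with zeta-regularized determinants. Lemmas \ref{frechet} and \ref{closed} hold for pairs with the same proofs, apart from the statements on $K_0$ and on residues. The trace $\tau$ is continuous and vanishes on the pair defined by $\Op_s(a)$. Hence $\tau(P_s)=O(s^\infty)$ for every semiclassical family.

\smallskip
In both settings, along a smooth path of differential operators as above we have
\begin{equation}\label{dL}
dL(A)=\tau(A^{-1}dA).
\end{equation}
In (R) this follows from $d\Tr e^{-tA}=-t\Tr(dA\,e^{-tA})$, since the coefficient of $t^{-1}$ in $\Tr(dA\,e^{-tA})$ is $m^{-1}\Res(A^{-1}dA)$. In (F) the complex powers form a holomorphic family of pairs, as their symbols are local. Thus the difference of the two zeta functions is the entire function $\tau(A^{-z})$, and its differential is $-z\,\tau(A^{-z-1}dA)$.

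\subsection{Determinants}
Call $P\in\Psi^m$ \emph{positive} if it is nonnegative and has an inverse in $\Psi^{-m}$ in the given setting. Positive operators of order $m$ form a convex set. This is seen by multiplying on both sides by a positive operator of order $-m/2$ and using Proposition~\ref{facts}.

Let $\varkappa$ be a common multiple of $1,\dots,r$. On any Hermitian bundle with a unitary connection set
\begin{equation}\label{As}
A_s=1+\sum_j(s^2\nabla_j^*\nabla_j)^{\varkappa/j},
\end{equation}
where $\nabla_j$ is the covariant derivative along $V_j$. This is an even elliptic semiclassical family of order $2\varkappa$. In particular, $A_s$ is a positive differential operator for small $s$.

\begin{lemma}\label{ell}
There is a unique real function $\ell$ on the positive operators of integer order $m\geq0$ such that $d\ell=\tau(P^{-1}dP)$, $\ell(P^j)=j\ell(P)$ for $j\geq1$, and $\ell=L$ on differential operators of order $2\varkappa$. It is additive under direct sums and invariant under unitary bundle maps.
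\end{lemma}

\begin{proof}
The one-form $\tau(P^{-1}dP)$ is real and closed. Fix a positive differential operator $A$ of order $2\varkappa$. On operators of order $m$ let $\ell$ be the primitive such that $\ell(A^{m/2\varkappa})=\frac m{2\varkappa}L(A)$. The functions $\ell(P^j)$ and $j\ell(P)$ have the same differential and agree at one point, so they are equal. By (\ref{dL}) we have $\ell=L$ on differential operators of order $2\varkappa$. The three properties force this definition, and the last assertion follows from uniqueness.
\end{proof}

For an invertible operator $g$ of order zero set $\ell_0(g)=\frac12\ell(g^*g)$. Then $d\ell_0=\operatorname{Re}\tau(g^{-1}dg)$, and $\ell_0=\ell$ on positive operators. Differentiating $\ell(h^*Ph)$ along the segment from $P=1$ to $P=g^*g$ shows that
\begin{equation}\label{mult}
\ell_0(gh)=\ell_0(g)+\ell_0(h).
\end{equation}

A \emph{weighted bundle} is an orthogonal sum $E=\bigoplus_{w\geq0}E_w$. An operator $P$ from $E$ to $E'$ is \emph{graded} if its component from $E_w$ to $E'_{w'}$ has order at most $w'-w$. A \emph{weight operator} on $E$ is a sum $W=\bigoplus W_w$, where $W_w$ is positive of order $w$. We set $\ell(W)=\sum\ell(W_w)$. If $P$ is graded and has a graded inverse, we define
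\begin{equation}
\LD(P)=\ell_0(W'^{-1}PW)+\ell(W')-\ell(W).
\end{equation}
The differential of the right-hand side with respect to $W$ and $W'$ is zero, so $\LD(P)$ does not depend on them. By (\ref{mult}) we have $\LD(PP')=\LD(P)+\LD(P')$. Moreover, $\LD$ is additive under direct sums and $d\LD=\operatorname{Re}\tau(P^{-1}dP)$.

\begin{lemma}\label{trivial}
We have $\LD(P)=0$ in each of the following cases:\smallskip

(i) $P=1+N$, where $N$ is nilpotent and $\tau(N^j)=0$ for all $j\geq1$. This holds when $N$ is strictly triangular.\smallskip

(ii) $P$ is a bundle isomorphism which preserves the weights.
\end{lemma}

\begin{proof}
In case (i) we integrate along the path $1+uN$. In case (ii) we use the polar decomposition. For the unitary factor $U$ we take $W'=UWU^{-1}$. The positive factor is joined to $1$ through bundle maps, and $\tau$ vanishes on these.
\end{proof}

\subsection{Semiclassical limits}
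The next proposition is the analytic input for Section~\ref{rumin}. Its proof rests on the link between heat coefficients and logarithmic singularities of Green kernels (cf.~\cite{Po3}).

\begin{proposition}\label{limit}
Let $P_s$ be a positive, even and elliptic semiclassical family of integer order $m\geq0$.\smallskip

1) In setting (R), $\ell(P_s)$ has an asymptotic expansion in the powers $s^{2i-n}$, $i\geq0$.\smallskip

2) In setting (F), $\ell(P_s)=O(s^\infty)$.
\end{proposition}

\begin{proof}
Set $P_{s,u}=(1-u)A_s^m+uP_s^{2\varkappa}$. These families are even and elliptic, and Lemma~\ref{ell} gives
\[
2\varkappa\,\ell(P_s)=mL(A_s)+\int_0^1\tau(P_{s,u}^{-1}\partial_uP_{s,u})\,du.
\]
By Lemma~\ref{closed} the integral has the required behavior in both settings. It remains to deal with $L(A_s)$.

Let $T^2=(\R/2\pi\mathbb Z)^2$, and filter $M\times T^2$ by giving the directions of $T^2$ the degree $\varkappa$. Then $B_s=A_s+s^2\Delta_{T^2}$ is an even elliptic semiclassical family on $M\times T^2$. By the Poisson formula,
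\begin{equation}\label{poisson}
\Tr e^{-tB_s}=\Tr e^{-tA_s}\cdot\frac\pi{ts^2}\sum_{l\in\mathbb Z^2}e^{-\pi^2|l|^2/ts^2}.
\end{equation}

In setting (R) we take the coefficient of $t^{-1}$ and get $\Res B_s^{-1}=2\varkappa\pi s^{-2}z(A_s)$. By Lemma~\ref{closed} the left-hand side has an expansion in the powers $s^{2i-n-2}$. This proves 1).

In setting (F) let $\Theta_s(t)$ be the difference of the heat traces of $A_s^F$ and $A_s^{F'}$. It is $O(t^\infty)$ as $t\to0$, and $L(A_s)=-\int_0^\infty\Theta_s(t)\,dt/t$. Integrating (\ref{poisson}) gives
\[
\frac{s^2}\pi\tau(B_s^{-1})=-L(A_s)+\int_0^\infty\Theta_s(t)\sum_{l\neq0}e^{-\pi^2|l|^2/ts^2}\,\frac{dt}t.
\]
The left-hand side is $O(s^\infty)$. For $s\leq s_0$ we have $A_s-1\geq(s/s_0)^{2\varkappa}(A_{s_0}-1)$, so that $|\Theta_s(t)|\leq Ce^{-t}(1+(s^{2\varkappa}t)^{-Q})$. Since $t+\pi^2/ts^2\geq2\pi/s$, the last integral is $O(s^\infty)$ as well. This proves 2).
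\end{proof}

\section{The Rumin Complex}\label{rumin}

\subsection{Torsion of a graded complex}
Let $(E^\bullet,d)$ be a finite complex of weighted bundles and graded operators, in either setting. Assume that it has a graded contraction $h$, so that $dh+hd=1$. We define
\[
\cT(E,d)=\LD(d+h:E^{\rm even}\to E^{\rm odd}).
\]
To see that this makes sense, let $h'$ be another contraction and set $k=h'-h$. Then $(d+h')(d+h)=1+kd+h'h$. As $dk=-kd$, we have $kd=dhkd$. Hence $(kd)^2=0$ and $\tau(kd)=0$ in each degree, while $h'h$ lowers the degree. Thus $d+h$ is invertible, and Lemma~\ref{trivial} shows that $\cT(E,d)=-\LD(d+h':E^{\rm odd}\to E^{\rm even})$. In particular, $\cT(E,d)$ does not depend on $h$. It is additive under direct sums. It is also unchanged when $d$ is conjugated by operators as in Lemma~\ref{trivial}.

Let $W$ be a weight operator, and set $\tilde d=W^{-1}dW$ and $\tilde\Delta=\tilde d\tilde d^*+\tilde d^*\tilde d$. These operators have order zero. If $\tilde\Delta$ is invertible, then $W\tilde d^*\tilde\Delta^{-1}W^{-1}$ is a contraction, and
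\begin{equation}\label{formula}
\cT(E,d)=\frac12\sum_k(-1)^{k+1}k\,\ell(\tilde\Delta_k)+\sum_k(-1)^{k+1}\ell(W_k).
\end{equation}
Indeed, the projections onto the ranges of $\tilde d$ and $\tilde d^*$ are complementary. Let $P_k$ be $\tilde d^*\tilde d$ on the range of $\tilde d^*$ in degree $k$, extended by the identity, and define $P_k'$ similarly from $\tilde d\tilde d^*$. The trace property gives $\ell(P'_{k+1})=\ell(P_k)$. We have $\tilde\Delta_k=P_kP_k'$, and for $g=\tilde d+\tilde d^*\tilde\Delta^{-1}$ we have $g^*g=P_kP_k'^{-1}$ in degree $k$. Hence $\ell_0(g|_{E^{\rm even}})$ and the first term of (\ref{formula}) are both equal to $\frac12\sum(-1)^k\ell(P_k)$.

\subsection{The de Rham complex}
We give $\Lambda^\bullet T^*M$ the weights for which $V_j^*$ has weight $j$. In a frame $(X_i)$ adapted to the splitting, with dual frame $(X^i)$, we have $d=\sum X^i\wedge\nabla_{X_i}+T$, where $T$ is the bundle map given by the torsion of $\nabla$. The condition $[H^i,H^j]\subset H^{i+j}$ implies that $T$ does not lower the weight. Thus $d$ is graded, and $sd$ is an odd semiclassical family. From now on, in setting (F) we assume that $F$ and $F'$ are acyclic.

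\begin{proposition}\label{deRham}
On any closed filtered manifold $\cT(\Lambda^\bullet T^*M,d)$ is defined in both settings.\smallskip

1) In setting (R) it is zero when $n$ is odd.\smallskip

2) In setting (F) it has the same value as for the trivial filtration $H^1=TM$.
\end{proposition}

\begin{proof}
Choose a scalar symbol $\lambda\in S^1$ which is positive, has positive principal part, is even in $\xi$, and is equal to $1$ for $|\xi|\leq2$. Set $\Lambda_s=\Op_s(\lambda^{1/2})^*\Op_s(\lambda^{1/2})$, and let $W_s$ act as $\Lambda_s^w$ on forms of weight $w$. Then $\tilde d_s=W_s^{-1}(sd)W_s$ is an odd semiclassical family of order zero. At $s=0$ its symbol is exterior multiplication by $i\delta_{1/\lambda}\xi$. Therefore $\tilde\Delta_s$ is even, and at $s=0$ its symbol is $|\delta_{1/\lambda}\xi|^2$.

Let $\psi(x,\xi)$ be a real cutoff function which is even in $\xi$, is supported in $|\xi|<2$, and is equal to $1$ for $|\xi|\leq1$. Set $\Phi_s=\Op_s(\psi)^*\Op_s(\psi)$. This operator is smoothing, and $\tilde\Delta_s+\Phi_s$ is positive, even and elliptic. It follows that $\tilde\Delta_s$ is a Rockland operator for small $s$. In setting (F) its kernel consists of smooth forms which are closed and coclosed for $\tilde d_s$, so it is zero by acyclicity. Thus $\tilde\Delta_s$ is invertible in both settings, and a contraction exists. The complexes with differentials $d$ and $sd$ are conjugate by a bundle map. Hence $\cT(\Lambda^\bullet T^*M,d)$ is given by (\ref{formula}), with $\tilde\Delta_s$ and $W_s$, for every small $s$.

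In setting (R) we have $\ell(\tilde\Delta_s)=\ell(\tilde\Delta_s+\Phi_s)$. By Proposition~\ref{limit} the constant $\cT(\Lambda^\bullet T^*M,d)$ then has an asymptotic expansion in the powers $s^{2i-n}$. When $n$ is odd none of these powers is constant. This proves 1).

In setting (F) put $K_s=(\tilde\Delta_s+\Phi_s)^{-1}\Phi_s$, so that $\tilde\Delta_s=(\tilde\Delta_s+\Phi_s)(1-K_s)$. Using (\ref{mult}) and Proposition~\ref{limit} we get
\begin{equation}\label{fredholm}
\cT(\Lambda^\bullet T^*M,d)=\frac12\sum_k(-1)^{k+1}k\log\left|\frac{\det(1-K_{s,k}^F)}{\det(1-K_{s,k}^{F'})}\right|+O(s^\infty),
\end{equation}
where the determinants are Fredholm determinants.

We repeat the construction for the trivial filtration, with the same metric, connection and cutoff functions $\chi$ and $\psi$. Let $K_s^0$ be the resulting operator. The map $\Op_s$ and the product $\star$ are the same in the two calculi. By Lemma~\ref{closed}, up to errors which are $O(s^\infty)$ in trace norm, $K_s$ and $K_s^0$ are the quantizations of symbols in $C^\infty([0,1],S^{-\infty})$. Since $\star$ is local, the Taylor coefficients of these symbols are supported in $|\xi|<2$. In this region the Taylor series of $\tilde\Delta_s$ is that of $s^2(dd^*+d^*d)$ for both filtrations. Thus the two symbols have the same Taylor series, and $K_s-K_s^0$ is $O(s^\infty)$ in trace norm.

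It remains to bound $(1-K_s)^{-1}=1+\tilde\Delta_s^{-1}\Phi_s$. Let $h$ be a fixed graded contraction of $d$. Then $\tilde h_s=s^{-1}W_s^{-1}hW_s$ is a contraction of $\tilde d_s$, and its $L^2$-norm is bounded by a power of $s^{-1}$. From
\[
\|u\|^2=\langle\tilde h_su,\tilde d_s^*u\rangle+\langle\tilde d_su,\tilde h_s^*u\rangle
\]
we get $\|\tilde\Delta_s^{-1}\|\leq2\|\tilde h_s\|^2$. Therefore $(1-K_s)^{-1}(1-K_s^0)-1$ is $O(s^\infty)$ in trace norm. The right-hand sides of (\ref{fredholm}) for the two filtrations thus differ by $O(s^\infty)$. As the left-hand sides do not depend on $s$, this proves 2).
\end{proof}

\subsection{The invariants of Rumin--Seshadri and Haller}
The part $\partial$ of $d$ which preserves the weights is a bundle map. At $x$ it is the Chevalley--Eilenberg differential of $\fg_x$. As in \cite{Ha1}, we say that $M$ is \emph{pure} if each $H^k(\fg_x)$ has constant dimension and is concentrated in a single weight $w_k$. This is the setting in which the analytic torsion of the Rumin complex has been defined. It includes trivially filtered manifolds, contact manifolds and $(2,3,5)$ distributions.

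Assume that $M$ is pure. We split $\Lambda^kT^*M=\mathcal H^k\oplus B^k\oplus C^k$, where $B$ and $C$ are the ranges of $\partial$ and $\partial^*$, and $\mathcal H^k_x\simeq H^k(\fg_x)$. The component $\phi:C^k\to B^{k+1}$ of $d$ is the sum of the bundle isomorphism $\partial$ and a term which raises the weight. Hence it is invertible, and its inverse is a graded differential operator. The differential of the \emph{Rumin complex} \cite{Ru1, Ru2, DH1} is
\[
D_k:\mathcal H^k\to\mathcal H^{k+1},\qquad Du=\bigl(d(u-\phi^{-1}(du)_B)\bigr)_{\mathcal H}.
\]
It has order $m_k=w_{k+1}-w_k>0$. We take $\varkappa$ to be also a multiple of all the $m_k$, and set
\[
\Delta_k=(D_{k-1}D_{k-1}^*)^{\varkappa/m_{k-1}}+(D_k^*D_k)^{\varkappa/m_k}.
\]
These are nonnegative Rockland operators of order $2\varkappa$ \cite{DH1, Ha1}. The two invariants of \cite{RS, Ha1} are
\[
\mathcal Z(M)=\sum_k(-1)^kw_k\,z(\Delta_k),\qquad \log T_H(M,F)=\frac1{2\varkappa}\sum_k(-1)^{k+1}w_k\log\det\Delta_k^F,
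\]
where $F$ is an acyclic unitary flat bundle. For the trivial filtration $T_H$ is the Ray--Singer torsion $T_{RS}$; this fixes our normalization. On a contact manifold of dimension $2\nu+1$ Hodge duality gives
\[
\mathcal Z(M)=2\sum_{k=0}^{\nu}(-1)^{k+1}(\nu+1-k)\,z(\Delta_k)=2\kappa(0).
\]

\begin{lemma}\label{compare}
If $M$ is pure, then $\cT(\Lambda^\bullet T^*M,d)$ is equal to $\mathcal Z(M)$ in setting (R), and to $\log T_H(M,F)-\log T_H(M,F')$ in setting (F).
\end{lemma}

\begin{proof}
For sections $u$, $b$ and $c$ of $\mathcal H$, $B$ and $C$ set
\[
U(u+b+c)=(u-\phi^{-1}(du)_B)+d\phi^{-1}b+c.
\]
The operator $U$ is graded, and $U-1$ is strictly triangular for the order $B,\mathcal H,C$. It maps the sections of $\mathcal H$ onto the forms $\omega$ such that $\omega_B=(d\omega)_B=0$, and these form a subcomplex. Hence $U^{-1}dU=D\oplus\phi$. In particular, the Rumin complex twisted by $F$ or $F'$ is acyclic. By Lemma~\ref{trivial} we have $\LD(U)=\LD(\phi)=0$ in each degree. Therefore $\cT(\Lambda^\bullet T^*M,d)=\cT(\mathcal H,D)$.

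We compute the latter with $W_k=\Delta_k^{w_k/2\varkappa}$. Since $D_k\Delta_k=\Delta_{k+1}D_k$, the operator $W_{k+1}^{-1}D_kW_k=D_k\Delta_k^{-m_k/2\varkappa}$ is the partial isometry in the polar decomposition of $D_k$. Thus $\tilde\Delta=1$, and (\ref{formula}) gives
\[
\cT(\mathcal H,D)=\frac1{2\varkappa}\sum_k(-1)^{k+1}w_kL(\Delta_k).
\]
The lemma follows from the definition of $L$ in each setting.
\end{proof}

Combining Lemma~\ref{compare} with the first part of Proposition~\ref{deRham} we obtain:

\begin{theorem}\label{kappa}
On every closed pure filtered manifold of odd dimension we have $\mathcal Z(M)=0$. In particular, $\kappa(0)=0$ on every closed contact manifold, and $\mathcal Z(M)=0$ for every $(2,3,5)$ distribution on a closed manifold.
\end{theorem}

The second part gives the relative Cheeger--M\"uller theorem.

\begin{theorem}\label{CM}
Let $M$ be a closed pure filtered manifold, and let $F$ and $F'$ be acyclic unitary flat bundles of the same rank. Then
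\[
\frac{T_H(M,F)}{T_H(M,F')}=\frac{T_{RS}(M,F)}{T_{RS}(M,F')}.
\]
Hence the left-hand side is the quotient of the Reidemeister torsions of $F$ and $F'$, and it does not depend on the filtration.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{compare} to the given filtration and to the trivial one. The two values agree by Proposition~\ref{deRham}. The last assertion is then the theorem of Cheeger \cite{Ch} and M\"uller \cite{Mu}.
\end{proof}

\end{document}
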